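\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{rems}[dfs]{Remark}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}

\title[Comparison theory and approximately inner flips]
{Comparison theory and approximately inner flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an infinite-dimensional C$^*$-algebra with approximately inner flip need not absorb the Jiang-Su algebra $\JS$. Our example is a unital simple ASH algebra $A$ with $A \otimes A \cong \JS$. It has infinite radius of comparison and infinite stable rank, is not finitely generated, and contains no unital copy of $\JS$. More generally, for each $k$ we construct an algebra whose first $k$ tensor powers have all of these defects and whose higher tensor powers are isomorphic to $\JS$. The transition is located by Toms' dimension-rank bound for recursive subhomogeneous algebras. We also construct a finite simple nuclear C$^*$-algebra whose tensor square is $\mathcal{O}_2$, so that an approximately inner flip does not even imply the dichotomy between stable finiteness and pure infiniteness.
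\end{abstract}

\maketitle

\section{Introduction}

The flip automorphism plays a decisive part in Connes' classification of injective factors. A $\mathrm{II}_1$ factor with separable predual whose flip is approximately inner is hyperfinite, and in particular it absorbs the hyperfinite factor tensorially (\cite{Co}). Effros and Rosenberg carried the notion over to C$^*$-algebras in \cite{ER}. A unital separable C$^*$-algebra $A$ has {\it approximately inner flip} if there are unitaries $u_n$ in the minimal tensor product $A \otimes A$ such that
\[
\Vert u_n (a \otimes b) u_n^* - b \otimes a \Vert \longrightarrow 0, \ \ \forall a,b \in A.
\]
They showed that such an algebra is simple and nuclear, and has at most one tracial state. The C$^*$-algebraic counterpart of absorbing the hyperfinite factor is {\it $\JS$-stability}, that is, absorption of the Jiang-Su algebra $\JS$ of \cite{JS}. One is therefore led to ask whether an infinite-dimensional unital separable C$^*$-algebra with approximately inner flip must be $\JS$-stable. In this article we show that the answer is no.

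The available evidence pointed the other way. If $A \neq \mathbb{C}$ has approximately inner flip, then its infinite tensor power is strongly self-absorbing (\cite{TW}), and Winter proved that strongly self-absorbing algebras are $\JS$-stable (\cite{W}). Tikuisis determined which classifiable C$^*$-algebras have approximately inner flip (\cite{Ti}, corrected in \cite{EST}), but there regularity is a hypothesis. To our knowledge, every unital example in the literature is either a matrix algebra or $\JS$-stable, and it has remained open whether there are others.

\begin{thms}\label{flip}
There is a unital simple separable approximately subhomogeneous (ASH) algebra $A$ such that $A \otimes A \cong \JS$ and $A$ is not $\JS$-stable. This algebra has approximately inner flip.
\end{thms}

\noindent
Theorem \ref{flip} comes from the case $k=1$ of the next result, which also shows how far from regular $A$ is. We write $A^{\otimes l}$ for the $l$-fold tensor power of $A$.

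\begin{thms}\label{roots}
Let $k \in \mathbb{N} \cup \{\infty\}$. There is a unital simple separable ASH algebra $A$, with a unique tracial state and with $(\K_0(A),[1],\K_1(A)) \cong (\mathbb{Z},1,0)$, such that the following statements hold for every $l \in \mathbb{N}$:
\begin{enumerate}
\item[(i)] if $l>k$, then $A^{\otimes l} \cong \JS$;
\item[(ii)] if $l \leq k$, then $A^{\otimes l}$ has infinite radius of comparison and infinite stable rank, is not finitely generated, and contains no unital copy of $\JS$.
\end{enumerate}
\end{thms}

\noindent
There is a companion result for algebras without traces.

\begin{thms}\label{otwo}
There is a unital simple separable nuclear C$^*$-algebra $B$ which is finite and satisfies $B \otimes B \cong \mathcal{O}_2$. This algebra has approximately inner flip, but it is neither stably finite nor purely infinite, and it is not $\JS$-stable.
\end{thms}

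Our starting point is \cite{To2}. There Toms bounds the radius of comparison of a recursive subhomogeneous algebra by half the ratio of its topological dimension to its matrix size. He then prescribes the limit of this ratio along a Villadsen system, and uses characteristic classes to show that the bound is attained. We prescribe the {\it order of growth} of the ratio instead. Dimensions add under tensor products, while matrix sizes multiply. If the dimension of the building blocks grows a little faster than the $k^{\mathrm{th}}$ power of the matrix size, then there is room for Euler class obstructions in $A^{\otimes k}$, and yet Toms' bound forces strict comparison in $A^{\otimes (k+1)}$. Classification then identifies the latter algebra, and shows that all of its automorphisms are approximately inner, provided that $A$ has the $\K$-theory and traces of $\JS$.

That proviso is the difficulty. The obstructions which survive in the monotracial algebras of Villadsen (\cite{V}) are carried by line bundles, and these bundles also make $\K_0$ large. We use line bundles over real projective spaces, whose reduced $\K$-theory is $2$-primary torsion, and we place them at one end of a dimension drop algebra whose other end is a matrix algebra of odd size. The dimension drop removes the torsion from $\K$-theory. The bundles persist in a quotient, where their Euler classes can be read modulo two.

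Let us record what we have borrowed. Twisting point evaluations by line bundles, and the resulting lower bound on stable rank, are due to Villadsen (\cite{V}). Our building blocks generalise those of Jiang and Su (\cite{JS}). Generalised mapping tori were used to control the $\K_0$-group of Villadsen-type algebras by Elliott and Villadsen (\cite{EV}) and by Toms (\cite{To1}). The use of an Euler class to find a common reducing subspace for finitely many elements is due to Elliott, Li, and Niu, who obtained from it a simple algebra which is not singly generated (\cite{ELN}). Simple algebras, and tensor products of such, which contain no unital copy of $\JS$ appear in \cite{DHTW} and \cite{RR}, and the regularising effect of tensor powers is studied in \cite{DT}. The combinatorics behind Theorem \ref{otwo} are those of R{\o}rdam's simple algebra with a finite and an infinite projection (\cite{R2}). We transplant them to a cone, and use a Toeplitz-Pimsner algebra in the manner of Kumjian (\cite{Ku}) in order to make the $\K$-theory vanish.

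Section 2 gathers the results that we quote. Section 3 introduces the building blocks and the maps between them. Section 4 constructs the algebras of Theorem \ref{roots} and studies their tensor powers. Section 5 constructs the algebra of Theorem \ref{otwo}. Section 6 deduces the three theorems.

\section{Preliminaries}

\subsection{The radius of comparison}
Let $A$ be a unital stably finite C$^*$-algebra. For positive $a,b \in \M_\infty(A)$, write $a \precsim b$ if $v_n^* b v_n \to a$ for some sequence $(v_n)$ in $\M_\infty(A)$. For a normalised $2$-quasitrace $\tau$, set $d_\tau(a) = \lim_n \tau(a^{1/n})$. The algebras to which we apply these notions are nuclear, so their quasitraces are traces (\cite{Ha}).

We say that $A$ has {\it $r$-strict comparison} if $a \precsim b$ whenever $d_\tau(a) + r < d_\tau(b)$ for every $\tau$. The case $r=0$ is {\it strict comparison}. The {\it radius of comparison} $\rc(A) \in [0,\infty]$ is the infimum of those $r \geq 0$ for which $A$ has $r$-strict comparison.

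\begin{thms}[Toms, Theorem 5.1 and Corollary 5.4 of \cite{To2}]\label{toms}
\
\begin{enumerate}
\item[(i)] If a separable recursive subhomogeneous algebra $R$ has a decomposition with base spaces $X_s$ and matrix sizes $n(s)$, then
\[
\rc(R) \leq \max_s \frac{\dim(X_s)}{2n(s)}.
\]
\item[(ii)] Let $A$ be the limit of a sequence of unital stably finite C$^*$-algebras $A_j$ with unital connecting maps. If $A$ is simple and $\liminf_j \rc(A_j) = 0$, then $A$ has strict comparison.
\end{enumerate}
\end{thms}

\noindent
The bound in \cite{To2} is slightly better than the one stated in (i). We will use it in the following form, where $\mathrm{Prim}_s(R)$ denotes the space of kernels of $s$-dimensional irreducible representations of $R$.

\begin{lms}\label{prim}
Let $R$ be a unital separable C$^*$-algebra whose irreducible representations have bounded dimension. Suppose that each of them has dimension at least $N$, and that $\dim(\mathrm{Prim}_s(R)) \leq d$ for every $s$. Then $\rc(R) \leq d/(2N)$.
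\end{lms}

\begin{proof}
By \cite[Theorem 2.16]{Ph}, $R$ has a recursive subhomogeneous decomposition whose base spaces have dimension at most $d$. Evaluation at a point of a base space is a unital representation of $R$, so every matrix size is at least $N$. Now apply Theorem \ref{toms} (i).
\end{proof}

\subsection{Classification}
The next statement combines several known theorems.

\begin{thms}\label{class}
Let $A$ be a unital simple separable nuclear infinite-dimensional C$^*$-algebra satisfying the Universal Coefficient Theorem (UCT).
\begin{enumerate}
\item[(i)] If $A$ has a unique tracial state, strict comparison, and $(\K_0(A),[1],\K_1(A)) \cong (\mathbb{Z},1,0)$, then $A \cong \JS$.
\item[(ii)] If $A$ is not stably finite and $\K_*(A)=0$, then $A \otimes A \cong \mathcal{O}_2$.
\end{enumerate}
\end{thms}

\noindent
In (i), $A$ is $\JS$-stable by the theorem of Matui and Sato (\cite{MS}). Unital simple separable nuclear $\JS$-stable algebras with the UCT are classified by $\K$-theory, the class of the unit, traces, and their pairing; see \cite{CGSTW}, and \cite[Theorem 2]{STW} for the history. In (ii), $A \otimes A$ is purely infinite by Kirchberg's theorem (\cite[Theorem 4.1.10]{R1}). It is $\mathrm{KK}$-equivalent to zero, so the Kirchberg-Phillips theorem applies (\cite[Chapter 8]{R1}).

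We also need three further facts. Every automorphism of $\JS$ or of $\mathcal{O}_2$ is approximately inner (\cite{JS}, \cite{R1}). The algebra $\JS$ is singly generated (\cite{ThW}). A unital simple $\JS$-stable algebra is either stably finite or purely infinite (\cite{GJS}).

\subsection{Euler classes}
Vector bundles are complex and Hermitian, and $\theta$ denotes the trivial line bundle. Pull-backs along co-ordinate projections are suppressed from the notation. We write $e(V)$ for the top Chern class of $V$, and $e_2(V)$ for its reduction modulo two. If either class is nonzero, then every section of $V$ has a zero. We need a relative form of this fact.

\begin{lms}\label{relative}
Let $V$ be a vector bundle over a finite CW complex $W$ with $e_2(V) \neq 0$, and let $\Delta$ be the closed unit ball of $\mathbb{C}^d$. Let $s=(s_1,s_2)$ be a section of $\theta^{\oplus d} \oplus V$ over $\Delta \times W$ such that $\Vert s_1(z,w) - z \Vert <1$ for all $z \in \partial \Delta$ and $w \in W$. Then $s$ has a zero.
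\end{lms}

\begin{proof}
Since $s$ has no zero on $\partial \Delta \times W$, it pulls the mod $2$ Thom class back to a class in $H^*(\Delta \times W, \partial \Delta \times W;\mathbb{F}_2)$. This class vanishes if $s$ has no zero at all. The straight line from $s$ to the section $(z,w) \mapsto (z,0)$ consists of sections without zeros on $\partial \Delta \times W$. The class is therefore $u \times e_2(V)$, where $u$ generates $H^{2d}(\Delta,\partial \Delta;\mathbb{F}_2)$, and this is nonzero by the K\"unneth formula.
\end{proof}

\section{Dimension drop algebras over a vector bundle}

For a vector bundle $E$ over a compact space, $\End(E)$ denotes the C$^*$-algebra of continuous bundle endomorphisms of $E$.

\begin{dfs}\label{block}
Let $X$ be a connected finite CW complex, let $E$ be a vector bundle of rank $n \geq 1$ over $X$, and let $m \in \mathbb{N}$. Set
\[
D(E,m) = \{ f \in \mathrm{C}([0,1],\End(E) \otimes \M_m) \ | \ f(0) \in \End(E) \otimes 1, \ f(1) \in 1_E \otimes \M_m \}.
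\]
Define $\sigma: D(E,m) \to \End(E)$ and $\eta:D(E,m) \to \M_m$ by $f(0) = \sigma(f) \otimes 1$ and $f(1) = 1_E \otimes \eta(f)$.
\end{dfs}

\noindent
Note that $f(1)$ is required to be constant over $X$. There is an exact sequence
\begin{equation}\label{ext}
0 \longrightarrow \mathrm{C}_0((0,1)) \otimes \End(E) \otimes \M_m \longrightarrow D(E,m)
\stackrel{\sigma \oplus \eta}{\longrightarrow} \End(E) \oplus \M_m \longrightarrow 0.
\end{equation}
The irreducible representations of $D(E,m)$ are thus of three kinds: the maps $f \mapsto \sigma(f)(x)$, of dimension $n$; the map $\eta$, of dimension $m$; and the {\it interior evaluations} $f \mapsto f(t)(x)$ with $0<t<1$, of dimension $nm$.

\begin{lms}\label{ktheory}
Suppose that $X$ is a finite product of even-dimensional real projective spaces, and that $m$ is odd and coprime to $n$. Then $\K_0(D(E,m))$ is infinite cyclic with generator $[1]$, and $\K_1(D(E,m))=0$.
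\end{lms}

\begin{proof}
The reduced integral cohomology of $X$ is a finite $2$-group. By the Atiyah-Hirzebruch spectral sequence, $\K^1(X)$ is a finite $2$-group, and $\K^0(X) = \mathbb{Z} \oplus T$ for a finite $2$-group $T$. Up to sign, the boundary maps of (\ref{ext}) are
\[
\delta_0:\K^0(X) \oplus \mathbb{Z} \to \K^0(X), \ \ \delta_0(\xi,s) = m\xi - s[E],
\]
and multiplication by $m$ on $\K^1(X)$. The second map is bijective because $m$ is odd. Hence $\K_0(D(E,m)) \cong \ker \delta_0$ and $\K_1(D(E,m)) \cong \mathrm{coker}\, \delta_0$.

The image of $\delta_0$ contains $mT=T$. Modulo $T$, the map is $(a,s) \mapsto ma-sn$, which is onto. Thus $\delta_0$ is surjective. If $m\xi = s[E]$, then a comparison of ranks shows that $s=mt$ for an integer $t$. It follows that $m(\xi - t[E])=0$, and so $\xi = t[E]$. The kernel is therefore generated by $([E],m)$, which is the class of the unit.
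\end{proof}

\begin{lms}\label{rcblock}
If $m \leq n$, then for every $l \in \mathbb{N}$ we have
\[
\rc\left(D(E,m)^{\otimes l}\right) \leq \frac{l(\dim(X)+1)}{2m^l}.
\]
\end{lms}

\begin{proof}
By (\ref{ext}), the algebra $R=D(E,m)^{\otimes l}$ has a finite composition series in which each subquotient is a tensor product of $l$ algebras from the list
\[
\mathrm{C}_0((0,1)) \otimes \End(E) \otimes \M_m, \ \ \ \End(E), \ \ \ \M_m.
\]
Each subquotient is homogeneous of degree at least $m^l$, and its spectrum has dimension at most $l(\dim(X)+1)$. The space $\mathrm{Prim}_s(R)$ is metrisable, and is a finite union of locally closed subsets, each of which is one of these spectra. By the countable sum theorem, its dimension is also at most $l(\dim(X)+1)$. Apply Lemma \ref{prim}.
\end{proof}

We now construct the connecting maps. Let $L$ denote the complexification of the tautological real line bundle over $\RP^{2K}$.

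\begin{lms}\label{connect}
Let $\pi:D(E,m) \to \M_r$ be a finite direct sum of interior evaluations and copies of $\eta$. Let $K \in \mathbb{N}$, and set $E' = E \oplus (L \otimes \mathbb{C}^r)$, a bundle over $X \times \RP^{2K}$. There is an injective unital $*$-homomorphism $\phi:D(E,m) \to D(E',r)$ with the following properties:
\begin{enumerate}
\item[(i)] $\sigma(\phi(f)) = \sigma(f) \oplus (1_L \otimes \pi(f))$ for every $f \in D(E,m)$;
\item[(ii)] if $\beta$ is an irreducible representation of $D(E',r)$, then $\beta \circ \phi$ contains a multiple of $\pi$ whose dimension is at least $\frac{r}{n+r} \dim(\beta)$.
\end{enumerate}
\end{lms}

\begin{proof}
Every summand of $\pi$ has dimension divisible by $m$, so we may write $\mathbb{C}^r = \mathbb{C}^m \otimes \mathbb{C}^{r/m}$. Letting $t$ tend to $1$ joins an interior evaluation to a multiple of $\eta$, and the unitary group of $\M_r$ is connected. There is therefore a point-norm continuous path $(\pi_t)_{t \in [1/2,1]}$ of unital representations on $\mathbb{C}^r$, with $\pi_{1/2} = \eta \otimes 1_{r/m}$ and $\pi_1 = \pi$. Define $\alpha_t:D(E,m) \to \End(E) \otimes \M_r$ by
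\[
\alpha_t(f) = \left\{ \begin{array}{ll} f(2t) \otimes 1_{r/m}, & t \in [0,1/2] \\
1_E \otimes \pi_t(f), & t \in [1/2,1] \end{array} \right. .
\]
The two formulas agree at $t=1/2$. We have $\alpha_0(f) = \sigma(f) \otimes 1_r$ and $\alpha_1(f) = 1_E \otimes \pi(f)$.

Choose a continuous path $(u_t)_{t \in [0,1]}$ of unitaries on $\mathbb{C}^r \otimes \mathbb{C}^r$ from the identity to the unitary which exchanges the two factors. With respect to the decomposition
\[
E' \otimes \mathbb{C}^r = (E \otimes \mathbb{C}^r) \oplus (L \otimes \mathbb{C}^r \otimes \mathbb{C}^r),
\]
set
\[
\phi(f)(t) = \alpha_t(f) \oplus \left( 1_L \otimes u_t (\pi(f) \otimes 1_r) u_t^* \right).
\]
Then
\[
\phi(f)(0) = \left( \sigma(f) \oplus (1_L \otimes \pi(f)) \right) \otimes 1_r, \ \ \ \phi(f)(1) = 1_{E'} \otimes \pi(f).
\]
Thus $\phi$ maps into $D(E',r)$ and satisfies (i). It is injective because the elements $\alpha_t(f)$, $t \leq 1/2$, determine $f$.

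For (ii) we check the three kinds of irreducible representation. Those which factor through $\sigma$ have dimension $n+r$, and their composition with $\phi$ contains one copy of $\pi$. The composition of $\eta$ with $\phi$ is $\pi$ itself. Interior evaluations have dimension $(n+r)r$, and their composition with $\phi$ contains $r$ copies of $\pi$.
\end{proof}

\section{A simple limit and its tensor powers}

Throughout this section we fix $k \in \mathbb{N} \cup \{\infty\}$.

\subsection{The construction}
We define spaces $X_j$, bundles $E_j$ of rank $n_j$, and odd integers $m_j$ coprime to $n_j$. We set $D_j = D(E_j,m_j)$, and write $\sigma_j$ and $\eta_j$ for the maps of Definition \ref{block}. As soon as $D_j$ is defined, we fix a dense sequence $(f_{j,s})_{s \geq 0}$ in it. To begin, let $X_0$ be a point, $E_0 = \theta$, and $n_0=m_0=1$.

Suppose that $D_0,\ldots,D_j$ have been defined, together with injective unital maps between them, which we treat as inclusions. The norm of an element of $D_j$ is the supremum of its norms under interior evaluations. There is therefore a finite direct sum $\pi_j'$ of interior evaluations such that
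\begin{equation}\label{dense}
\Vert \pi_j'(f_{i,s}) \Vert \geq \Vert f_{i,s} \Vert/2, \ \ \forall i,s \leq j.
\end{equation}
Adding copies of $\eta_j$ to $\pi_j'$, we obtain a representation $\pi_j$ of dimension $m_{j+1}=m_j q$, where $q$ may be any sufficiently large integer. Choose $q \equiv 1 \ (\mathrm{mod} \ 2n_j)$ so large that
\begin{equation}\label{growth}
m_{j+1} \geq (j+1)^3 \, n_j^{j+1}.
\end{equation}
Set $n_{j+1} = n_j + m_{j+1}$. The integer $m_{j+1}$ is odd and coprime to $n_j$, and hence coprime to $n_{j+1}$. Now put
\begin{equation}\label{capacity}
K_{j+1} = (j+1) \, (n_j n_{j+1})^{\min\{k,j+1\}}, \ \ \ X_{j+1} = X_j \times \RP^{2K_{j+1}}.
\end{equation}
Let $L_{j+1}$ be the line bundle $L$ on the new factor, and set $E_{j+1} = E_j \oplus L_{j+1}^{\oplus m_{j+1}}$. Embed $D_j$ in $D_{j+1}$ by applying Lemma \ref{connect} to $\pi_j$.

Let $A$ be the limit of the sequence $(D_j)$. With the convention $L_0 = \theta$ we have
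\[
X_j = \prod_{s=1}^j \RP^{2K_s}, \ \ \ E_j = \bigoplus_{s=0}^j L_s^{\oplus m_s}.
\]
By (\ref{growth}), $n_j/2 \leq m_j \leq n_j$ for every $j$, and $n_j/n_{j+1} \to 0$.

\begin{props}\label{basic}
For every $l \in \mathbb{N}$, the algebra $A^{\otimes l}$ is unital, simple, separable, infinite-dimensional, and ASH. It has a unique tracial state, and
\[
(\K_0(A^{\otimes l}),[1],\K_1(A^{\otimes l})) \cong (\mathbb{Z},1,0).
\]
Moreover, the tracial state $\tau$ of $A$ satisfies $\tau|_{D_j} \geq \frac{1}{2} \, \mathrm{tr} \circ \pi_j$ for every $j$, where $\mathrm{tr}$ is the normalised trace.
\end{props}

\begin{proof}
Let $f \in D_i$ be nonzero, and choose $s$ with $\Vert f - f_{i,s} \Vert < \Vert f \Vert/4$. For $j \geq \max\{i,s\}$, (\ref{dense}) gives $\Vert \pi_j(f) \Vert \geq \Vert f \Vert /8$. By Lemma \ref{connect} (ii), no irreducible representation of $D_{j+1}$ annihilates $f$, and so $f$ is full in $D_{j+1}$. Every nonzero closed ideal of $A$ meets some $D_i$ nontrivially, whence $A$ is simple. It is infinite-dimensional because it contains $D_0 = \mathrm{C}([0,1])$.

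Each $D_j$ has a tracial state, and so $A$ has one. The extreme tracial states of $D_{j+1}$ are the normalised traces of its irreducible representations. By Lemma \ref{connect} (ii) and the Krein-Milman theorem, every tracial state $\tau$ of $A$ satisfies
\[
\tau|_{D_j} \geq \left( 1 - \frac{n_j}{n_{j+1}} \right) \mathrm{tr} \circ \pi_j.
\]
This proves the last assertion. It also gives $\Vert \tau|_{D_j} - \mathrm{tr} \circ \pi_j \Vert \leq 2n_j/n_{j+1} \to 0$, so that $\tau$ is unique.

The connecting maps are unital, so the $\K$-theory of $A$ is given by Lemma \ref{ktheory} and continuity. Finally, $A^{\otimes l}$ is the limit of the subhomogeneous algebras $D_j^{\otimes l}$. Simplicity and uniqueness of the trace pass to minimal tensor products, and the K\"unneth formula gives the $\K$-theory of $A^{\otimes l}$.
\end{proof}

\subsection{The high tensor powers}

\begin{props}\label{high}
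If $k<l<\infty$, then $A^{\otimes l}$ has strict comparison.
\end{props}

\begin{proof}
Let $j \geq k$. The sequence $(K_s)$ is increasing, so (\ref{capacity}) gives
\[
\dim(X_j) + 1 \leq 2jK_j+1 \leq 3j^2 (n_{j-1}n_j)^k.
\]
We have $m_j \geq n_j/2$ and $l \geq k+1$, while $n_j \geq j^3 n_{j-1}^k$ by (\ref{growth}). Lemma \ref{rcblock} therefore yields
\[
\rc\left(D_j^{\otimes l}\right) \leq \frac{3 l j^2 (n_{j-1}n_j)^k}{2 (n_j/2)^l}
\leq 2^{l+1} l \, \frac{j^2 n_{j-1}^k}{n_j} \leq \frac{2^{l+1} l}{j}.
\]
The conclusion follows from Theorem \ref{toms} (ii).
\end{proof}

\subsection{An Euler class computation}
For the rest of this section, fix $l \in \mathbb{N}$ with $l \leq k$. We continue to write $\sigma_j$ for the surjection
\[
\sigma_j^{\otimes l}: D_j^{\otimes l} \longrightarrow \End(E_j^{\boxtimes l}),
\]
where $E_j^{\boxtimes l}$ is the external tensor power of $E_j$, a bundle over $X_j^l$. For $i \leq j$, write
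\[
X_j^l = X_i^l \times W_{i,j}, \ \ \ E_j^{\boxtimes l} = F_i \oplus G_{i,j},
\]
where $F_i = E_i^{\boxtimes l}$ has rank $n_i^l$. By Lemma \ref{connect} (i),
\begin{equation}\label{reduce}
\sigma_j(f) \ \mbox{leaves} \ F_i \ \mbox{invariant and acts on it as} \ \sigma_i(f), \ \ \forall f \in D_i^{\otimes l}.
\end{equation}

\begin{lms}\label{euler}
Let $l \leq i \leq j$, let $1 \leq v \leq i \, n_i^l$, and let $x \in X_i^l$. Then the restriction of $G_{i,j}^{\oplus v}$ to $\{x\} \times W_{i,j}$ has nonzero mod $2$ Euler class.
\end{lms}

\begin{proof}
The ring $H^*(W_{i,j};\mathbb{F}_2)$ is the quotient of the polynomial ring on classes $w_{a,s}$ of degree one, where $1 \leq a \leq l$ and $i<s \leq j$, by the relations $w_{a,s}^{2K_s+1}=0$. Order the variables first by $s$ and then by $a$, and order the monomials lexicographically, with the largest variable counting most.

The bundle $G_{i,j}$ is a direct sum of line bundles $L_{s_1} \boxtimes \cdots \boxtimes L_{s_l}$ with $\max_a s_a > i$. On $\{x\} \times W_{i,j}$, the mod $2$ Euler class of such a summand is
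\[
\sum_{\{a \ | \ s_a>i\}} w_{a,s_a}^2.
\]
This is a nonzero polynomial. Let $N_{a,s}$ be the number of summands, counted with multiplicity, for which its leading term is $w_{a,s}^2$. In each of these summands all of $s_1,\ldots,s_l$ are at most $s$, and so $N_{a,s} \leq n_s^l$.

The Euler class of $G_{i,j}^{\oplus v}$ is represented by the product of the $v^{\mathrm{th}}$ powers of these polynomials. Its leading monomial is $\prod_{a,s} w_{a,s}^{2vN_{a,s}}$. For $s>i$ we have $l \leq \min\{k,s\}$, and so
\[
v N_{a,s} \leq i \, n_i^l \, n_s^l \leq s \, (n_{s-1}n_s)^{\min\{k,s\}} = K_s.
\]
The leading monomial therefore survives in the quotient ring. The surviving monomials form a basis of that ring, so the Euler class is nonzero.
\end{proof}

\subsection{The low tensor powers}

\begin{props}\label{fd}
Every finitely generated unital C$^*$-subalgebra of $A^{\otimes l}$ has a nonzero finite-dimensional representation.
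\end{props}

\begin{proof}
Let the subalgebra be generated by the unit and self-adjoint elements $a_1,\ldots,a_g$. Fix $i \geq \max\{g,l\}$ and $x \in X_i^l$, and put $N=n_i^l$. For $j \geq i$, choose self-adjoint elements $a_{h,j} \in D_j^{\otimes l}$ so that $a_{h,j} \to a_h$ as $j \to \infty$, for each $1 \leq h \leq g$.

The components of $\sigma_j(a_{1,j}),\ldots,\sigma_j(a_{g,j})$ which map $F_i$ into $G_{i,j}$ form a section of $\mathrm{Hom}(F_i,G_{i,j})^{\oplus g}$. Over $\{x\} \times W_{i,j}$ the bundle $F_i$ is trivial, so there we have a section of $G_{i,j}^{\oplus gN}$. By Lemma \ref{euler} it vanishes at some point $y_j$. The fibre of $F_i$ at $y_j$ is then invariant under the self-adjoint operators $\sigma_j(a_{h,j})(y_j)$. Restricting to this fibre gives self-adjoint matrices $b_{h,j} \in \M_N$ such that
\[
\Vert P(b_{1,j},\ldots,b_{g,j}) \Vert \leq \Vert P(a_{1,j},\ldots,a_{g,j}) \Vert
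\]
for every noncommutative polynomial $P$.

Since $N$ does not depend on $j$, we may pass to a subsequence along which each $b_{h,j}$ converges to some $b_h \in \M_N$. In the limit we have $\Vert P(b_1,\ldots,b_g) \Vert \leq \Vert P(a_1,\ldots,a_g) \Vert$. Hence $a_h \mapsto b_h$ extends to a unital representation.
\end{proof}

\begin{props}\label{rcinf}
We have $\rc(A^{\otimes l}) = \infty$.
\end{props}

\begin{proof}
Fix $i \geq l$, and let $f \in D_i$ be the function $t \mapsto t \cdot 1$. Then $\sigma_i(f)=0$, while $\pi_i(f)$ is invertible. By Proposition \ref{basic}, $d_\tau(f) \geq 1/2$. Let $b$ be the direct sum of $i$ copies of $f^{\otimes l}$. For the unique tracial state of $A^{\otimes l}$, again denoted by $\tau$, we have $d_\tau(b) \geq 2^{-l} i$.

Suppose that $1 \precsim b$. Then there are $j \geq i$ and a column $y \in (D_j^{\otimes l})^i$ such that $\Vert y^* b y - 1 \Vert <1$. Let $\epsilon$ be a unit section of the summand $\theta$ of $E_j^{\boxtimes l}$. The section $\sigma_j(b^{1/2}y)\epsilon$ of $(E_j^{\boxtimes l})^{\oplus i}$ has no zero. By (\ref{reduce}), the positive element $\sigma_j(f^{\otimes l})$ vanishes on $F_i$, so this section takes its values in $G_{i,j}^{\oplus i}$. This contradicts Lemma \ref{euler}.

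It follows that $\rc(A^{\otimes l}) \geq 2^{-l}i-1$, and $i$ was arbitrary.
\end{proof}

\begin{props}\label{srinf}
The stable rank of $A^{\otimes l}$ is infinite.
\end{props}

\begin{proof}
Let $g \in \mathbb{N}$. We must show that the left invertible columns of length $g$ are not dense in $(A^{\otimes l})^g$. Fix $i \geq \max\{g,l\}$, and put $d=g n_i^l$. The manifold $X_i^l$ has dimension at least $2K_i \geq 2d$, so it contains a copy of the closed unit ball $\Delta \subseteq \mathbb{C}^d$. Trivialise $F_i$ unitarily over $\Delta$, so that $F_i^{\oplus g}|_\Delta = \theta^{\oplus d}$, and let $\epsilon$ be a unit section of $F_i|_\Delta$. The map $\sigma_i$ is surjective, as is restriction to $\Delta$. There is therefore a column $c \in (D_i^{\otimes l})^g$ such that
\[
\sigma_i(c)(z)\epsilon(z) = z, \ \ \forall z \in \Delta.
\]

Suppose that $c$ is at distance less than one from a left invertible column $c'$. Left invertibility is an open condition, so we may assume that $c' \in (D_j^{\otimes l})^g$ for some $j \geq i$. Then $\sigma_j(c')\epsilon$ is a section of $\theta^{\oplus d} \oplus G_{i,j}^{\oplus g}$ over $\Delta \times W_{i,j}$ which has no zero. By (\ref{reduce}), its first component at $(z,w)$ is at distance less than one from $z$. Since $\Delta$ is contractible, the restriction of $G_{i,j}$ to $\Delta \times W_{i,j}$ is isomorphic to a bundle pulled back from $W_{i,j}$. Lemmas \ref{euler} and \ref{relative} now give a contradiction.
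\end{proof}

\section{A finite algebra with no traces and trivial $\K$-theory}

This section is devoted to the following statement.

\begin{props}\label{finite}
There is a unital simple separable nuclear C$^*$-algebra $B$ which is $\mathrm{KK}$-equivalent to zero, and which is finite but not stably finite.
\end{props}

\subsection{A Toeplitz-Pimsner algebra over a cone}
Set $Y = (\mathrm{S}^2)^{\mathbb{N}}$, $\Omega = Y \times (0,1]$, and $C = \mathrm{C}_0(\Omega)$. For a finite set $I \subseteq \mathbb{N}$, let $H_I$ be the tensor product of the Hopf line bundles on the co-ordinates in $I$. In particular, $H_\emptyset = \theta$.

Fix an injective map $\nu:(\mathbb{N} \cup \{0\}) \times \mathbb{N} \to \mathbb{N} \backslash \{1\}$ and a dense sequence $(c_j,t_j)_{j \geq 1}$ in $\Omega$, and put $t_0=1$. For $j \geq 0$, define $\lambda_j:\Omega \to \Omega$ by
\[
\lambda_j(y,t) = \left( (c_{j,1},\ldots,c_{j,j},y_{\nu(j,j+1)},y_{\nu(j,j+2)},\ldots), \ t_j \right).
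\]
Every tail of our sequence is dense, and a basic open set involves only finitely many co-ordinates. Hence
\begin{equation}\label{minimal}
\mbox{each nonempty open subset of} \ \Omega \ \mbox{contains} \ \lambda_j(\Omega) \ \mbox{for infinitely many} \ j.
\end{equation}

Let $\mathcal{E}_j$ be the Hilbert $C$-module of sections of $H_{\{\nu(j,1),\ldots,\nu(j,j)\}}$ which vanish at infinity, with the left action $f \cdot \xi = (f \circ \lambda_j)\xi$. Thus $\mathcal{E}_0=C$ as a right module. The direct sum $\mathcal{E} = \bigoplus_{j \geq 0} \mathcal{E}_j$ is full, and its left action is injective and nondegenerate.

The Fock module of $\mathcal{E}$ is $\mathcal{F} = \bigoplus_w \mathcal{F}_w$. Here $w=j_1 \cdots j_n$ runs over the finite words in the letters $0,1,2,\ldots$, and
\[
\mathcal{F}_w = \mathcal{E}_{j_1} \otimes_C \cdots \otimes_C \mathcal{E}_{j_n}, \ \ \ \mathcal{F}_\emptyset = C.
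\]
An element $f \in C$ acts on $\mathcal{F}_w$ as multiplication by $f \circ \lambda_{j_1} \circ \cdots \circ \lambda_{j_n}$. We have $\lambda_j^* H_I \cong H_{\nu(j, I \backslash \{1,\ldots,j\})}$. It follows by induction that $\mathcal{F}_w$ is the module of sections of $H_{I(w)}$ which vanish at infinity, where
\[
I(\emptyset) = \emptyset, \ \ \ I(wj) = \nu \left( j, I(w) \cup \{1,\ldots,j\} \right).
\]

For $\xi \in \mathcal{F}_w$, let $T_\xi$ be the operator $\zeta \mapsto \xi \otimes \zeta$ on $\mathcal{F}$; for the empty word this is the left action of $C$. The Toeplitz-Pimsner algebra $\mathcal{T}$ is the closed linear span of the products $T_\xi T_\zeta^*$. It is separable and nuclear (\cite[Theorem 7.2]{Ka}), and the inclusion $C \subseteq \mathcal{T}$ is a $\mathrm{KK}$-equivalence (\cite[Theorem 4.4]{Pi}). Since $C$ is a cone, $\mathcal{T}$ is $\mathrm{KK}$-equivalent to zero.

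\begin{lms}\label{simple}
The algebra $\mathcal{T}$ is simple.
\end{lms}

\begin{proof}
Compression to $\mathcal{F}_\emptyset$ defines a positive contraction $\Phi:\mathcal{T} \to C$. It is the identity on $C$, and it annihilates $T_\xi T_\zeta^*$ if either of the two words involved is nonempty.

Let $J$ be a nonzero closed ideal, and let $z \in J$ be positive and nonzero. There is a finite sum $\xi$ of vectors from the modules $\mathcal{F}_w$ such that $\langle \xi, z\xi \rangle \neq 0$. Defining $T_\xi$ by linearity, we have $\Phi(T_\xi^* z T_\xi) = \langle \xi, z \xi \rangle$. We may therefore assume that $f = \Phi(z)$ has norm one. Choose a finite sum
\[
z' = f' + \sum_a T_{\xi_a} T_{\zeta_a}^*, \ \ \ \Vert z-z' \Vert < 1/4,
\]
where $f' \in C$, and where $\xi_a$ and $\zeta_a$ lie in summands of $\mathcal{F}$ indexed by words which are not both empty. Applying $\Phi$ gives $\Vert f-f' \Vert<1/4$.

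By (\ref{minimal}), there is a letter $j$ which occurs in none of these words and satisfies $f \circ \lambda_j > 3/4$. Let $\mu \in \mathcal{E}_j$ have norm one. For each $a$, at least one of $T_\mu^* T_{\xi_a}$ and $T_{\zeta_a}^* T_\mu$ is zero. Hence
\[
T_\mu^* z' T_\mu = (f' \circ \lambda_j) \langle \mu,\mu \rangle.
\]
This element of $C$ has norm at least $1/2$, and lies within $1/4$ of $J$. The quotient map by $J$ is thus not isometric on $C$, and so $J$ contains a nonzero positive element $g \in C$.

Using (\ref{minimal}) again, choose $j$ with $g \circ \lambda_j>0$. The functions $T_\mu^* g T_\mu = (g \circ \lambda_j)\langle \mu,\mu \rangle$, for $\mu \in \mathcal{E}_j$, belong to $J$ and have no common zero. Hence $C \subseteq J$. Since $T_\xi^* T_\xi \in C$ for every $\xi \in \mathcal{F}_w$, we conclude that $J=\mathcal{T}$.
\end{proof}

\subsection{A finite projection}

\begin{proof}[Proof of Proposition \ref{finite}]
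{\bf Step 1.} We first find a projection, using a scaling element as in \cite{BC}. Define $h \in C$ by $h(y,t) = \max\{0,2t-1\}$. Regard $h^{1/2}$ as a vector in $\mathcal{E}_0$, and let $x \in \mathcal{T}$ be its creation operator. Then $x^*x=h$, and $hx=x$ because $h \circ \lambda_0=1$. It follows that
\[
v = x + (1-h)^{1/2}
\]
is an isometry in the unitisation of $\mathcal{T}$, with $v-1 \in \mathcal{T}$. Set $p = 1-vv^* \in \mathcal{T}$ and $B = p\mathcal{T}p$.

Restricting sections to $Y \times \{1\}$ gives an action of $\mathcal{T}$ on the Hilbert $\mathrm{C}(Y)$-module $\mathcal{H} = \bigoplus_w \Gamma(H_{I(w)})$, where $\Gamma$ denotes sections over $Y$. The element $h$ acts on the $w^{\mathrm{th}}$ summand as a scalar $s_w \in [0,1]$, and $s_w=1$ if $w$ is empty or begins with $0$. We have $I(0w)=I(w)$. The operator $x$ maps the summand indexed by $w$ to the one indexed by $0w$, and it does so by $s_w^{1/2}$ times the canonical identification.

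Let $\mathcal{W}$ be the set of nonempty words which do not begin with $0$. For $w \in \mathcal{W} \cup \{\emptyset\}$, the summands indexed by $w,0w,00w,\ldots$ span a submodule $\ell^2 \otimes \Gamma(H_{I(w)})$, and $\mathcal{H}$ is the direct sum of these submodules. On each of them $v$ acts as $v_w \otimes 1$, where, for the standard basis $(\delta_a)_{a \geq 0}$ of $\ell^2$,
\[
v_w \delta_0 = (1-s_w)^{1/2} \delta_0 + s_w^{1/2} \delta_1, \ \ \ v_w \delta_a = \delta_{a+1} \ \ (a \geq 1).
\]
The isometry $v_w$ has one-dimensional cokernel. Therefore
\begin{equation}\label{range}
p\mathcal{H} \cong \Gamma(\theta) \oplus \bigoplus_{w \in \mathcal{W}} \Gamma(H_{I(w)}).
\end{equation}
In particular $p \neq 0$. By Lemma \ref{simple}, $B$ is a full corner of $\mathcal{T}$. It is thus unital, simple, separable, nuclear, and $\mathrm{KK}$-equivalent to zero.

\vspace{2mm}
\noindent
{\bf Step 2.} We show that $B$ is finite, following \cite{R2}. Define $\kappa(\emptyset)=1$ and $\kappa(wj) = \nu(j,\kappa(w))$. Since $\nu$ is injective and omits the value $1$, the map $\kappa$ is injective on words. Induction on the length of $w$ shows that $\kappa(w) \in I(w)$ for every $w \in \mathcal{W}$.

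Let $S \subseteq \mathcal{W}$ be finite and nonempty, and put $V = \bigoplus_{w \in S} H_{I(w)}$. Let $\gamma_i$ be the Euler class of the $i^{\mathrm{th}}$ Hopf bundle. Then
\[
e(V) = \prod_{w \in S} \ \sum_{i \in I(w)} \gamma_i.
\]
The square-free monomials in the $\gamma_i$ are linearly independent, all other monomials vanish, and the coefficient of $\prod_{w \in S} \gamma_{\kappa(w)}$ is positive. Hence $e(V) \neq 0$.

Suppose that $p$ is infinite. Since $\mathcal{T}$ is simple, $p$ is then properly infinite (\cite{Cu}), and so $p\mathcal{H} \oplus p\mathcal{H}$ embeds isometrically in $p\mathcal{H}$. By (\ref{range}), $p\mathcal{H}$ contains two orthonormal vectors. Truncating them gives two pointwise linearly independent sections of $\theta \oplus V$, for some $V$ as above. Thus $\theta \oplus V \cong \theta \oplus \theta \oplus V'$, where $V'$ has smaller rank than $V$. The bundles $V$ and $V'$ have the same Chern classes, and so $e(V)=0$, a contradiction.

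\vspace{2mm}
\noindent
{\bf Step 3.} We show that $B$ is not stably finite. Choose a positive contraction $h' \in C$ with $h'h=h$. Then $h'x=xh'=x$, and so $h'$ acts as a unit on $v-1$ and on $v^*-1$. It therefore acts as a unit on each of the projections
\[
1-v^N (v^*)^N = \sum_{a=0}^{N-1} v^a p (v^*)^a.
\]
The summands on the right are mutually orthogonal and equivalent to $p$. It follows that $p^{\oplus N} \precsim (h'-1/2)_+$ for every $N$. On the other hand, $p$ is full, and so $(h'-1/2)_+ \precsim p^{\oplus M}$ for some $M$. Hence $p^{\oplus (M+1)} \precsim p^{\oplus M}$, and the unit of $\M_M(B)$ is infinite.
\end{proof}

\section{Applications}

\subsection{Tensor roots of the Jiang-Su algebra}

\begin{proof}[Proof of Theorem \ref{roots}]
Let $A$ be the algebra constructed in Section 4 for the given $k$. Proposition \ref{basic} gives its trace and $\K$-theory, and those of its tensor powers. All of these algebras are ASH, and so they are nuclear and satisfy the UCT.

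If $l>k$, then $A^{\otimes l}$ has strict comparison by Proposition \ref{high}. Theorem \ref{class} (i) shows that $A^{\otimes l} \cong \JS$.

If $l \leq k$, then the radius of comparison and the stable rank of $A^{\otimes l}$ are infinite by Propositions \ref{rcinf} and \ref{srinf}. A simple infinite-dimensional C$^*$-algebra has no nonzero finite-dimensional representation. By Proposition \ref{fd}, no unital subalgebra of $A^{\otimes l}$ can therefore be simple, infinite-dimensional, and finitely generated. This applies to $A^{\otimes l}$ itself, which is thus not finitely generated. It also rules out a unital copy of $\JS$, since $\JS$ is singly generated.
\end{proof}

\subsection{The flip}

\begin{proof}[Proof of Theorem \ref{flip}]
Let $A$ be given by Theorem \ref{roots} with $k=1$. It contains no unital copy of $\JS$, so it is not $\JS$-stable. The flip is an automorphism of $A \otimes A \cong \JS$, and every automorphism of $\JS$ is approximately inner.
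\end{proof}

\begin{proof}[Proof of Theorem \ref{otwo}]
Let $B$ be given by Proposition \ref{finite}. It satisfies the UCT and has zero $\K$-theory. It is not stably finite, and hence it is infinite-dimensional. By Theorem \ref{class} (ii), $B \otimes B \cong \mathcal{O}_2$. Every automorphism of $\mathcal{O}_2$ is approximately inner, so $B$ has approximately inner flip. Being finite, $B$ is not purely infinite. Since it is not stably finite either, it is not $\JS$-stable.
\end{proof}

\begin{rems} {\rm
Winter's theorem says that the infinite tensor power of an algebra $A \neq \mathbb{C}$ with approximately inner flip is $\JS$-stable. Theorems \ref{flip} and \ref{otwo} show that the first power need not be, with or without a trace. In both of our examples the second power is $\JS$-stable, and this is how we know that the flip is approximately inner. We make no claim about the flip for the algebras of Theorem \ref{roots} with $k \geq 2$. We do not know whether $A \otimes A$ is $\JS$-stable for every infinite-dimensional unital separable $A$ with approximately inner flip.}
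\end{rems}

\end{document}
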